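\documentclass[a4paper,12pt]{article}
\usepackage{amsmath}
\usepackage{latexsym}
\numberwithin{equation}{section}

\def\R{{\bf R}}
\def\Sp{{\bf S}^3}
\def\e{{\varepsilon}}
\def\wt{\widetilde}
\def\wh{\widehat}
\def\p{\partial}
\def\step#1{\vskip8pt\par\noindent{\bf #1}\par}
\def\pf{\par\noindent{\bf Proof.} }
\def\qed{\hfill$\Box$\vskip8pt}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]

\title{The criterion for global existence of small solutions
to nonlinear wave equations\\ in four space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
In four space dimensions, the general theory for nonlinear wave equations
gives global small solutions if the nonlinear term does not contain
the square of the unknown function, and almost global ones otherwise.
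Takamura and Wakasa asked for a criterion, in the spirit of the null condition,
which separates the global case from the almost global one.
We show that the absence of the square is necessary as well as sufficient.
For every fully nonlinear equation which contains it,
and for an open dense set of data,
the solution of initial size $\e$ leaves a fixed neighborhood of zero
at time $\exp\{(s_*+o(1))\e^{-2}\}$, where $0<s_*<\infty$.
No sign condition is imposed on the equation or on the data.
\par
We also show that exceptional data do exist.
For example, $u_{tt}-\Delta u=u^2-u_t^2$ has a global solution
for any radially symmetric data supported in the unit ball and small $\e$,
in spite of the critical blow-up term.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
We begin by recalling the general theory for the initial value problem
\begin{equation}
\label{IVP}
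\left\{
\begin{array}{l}
\Box u\equiv u_{tt}-\Delta u=H(u,Du,D_xDu)\quad\mbox{in}\quad\R^4\times[0,\infty),\\
u(x,0)=\e f(x),\ u_t(x,0)=\e g(x).
\end{array}
\right.
\end{equation}
Here $u$ is real valued, $f,g\in C_0^\infty(\R^4)$, $\e>0$ is small, and
\[
Du=(\p_au)_{0\le a\le4},\quad
D_xDu=(\p_a\p_bu)_{0\le a,b\le4,\ a+b\ge1},\quad\p_0=\p_t.
\]
The function $H=H(\wh\lambda)$ of $\wh\lambda=(\lambda;(\lambda_a);(\lambda_{ab}))$
is smooth near $\wh\lambda=0$ and satisfies $H(\wh\lambda)=O(|\wh\lambda|^2)$.
We write $H[u]=H(u,Du,D_xDu)$.
\par
H\"ormander \cite{H91} proved that (\ref{IVP}) has a global small solution if
\begin{equation}
\label{Hor}
\p_u^2H(0)=0.
\end{equation}
Without (\ref{Hor}) he obtained the lower bound $\exp(c\e^{-1})$ of the lifespan,
and Li and Zhou \cite{LZ95} improved it to $\exp(c\e^{-2})$.
See also Lindblad and Sogge \cite{LS96},
and for exterior domains and systems,
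Zha and Zhou \cite{ZZ15} and Metcalfe and Morgan \cite{MM}.
For the model $H=u^2$, which has Strauss' critical power,
the blow-up is due to Yordanov and Zhang \cite{YZ06} and Zhou \cite{Z07},
and the upper bound $\exp(C\e^{-2})$ is due to Takamura and Wakasa \cite{TW11}.
These proofs rest on the positivity of the nonlinear term.
\par
In three space dimensions, the null condition of Klainerman \cite{Kl86}
and Christodoulou \cite{Chri86} singles out quadratic terms
for which almost global solutions are in fact global.
Takamura and Wakasa \cite{TW14a,TW14b} raised the problem of finding
the corresponding criterion in four dimensions:
which terms can be added to $u^2$ so that the blow-up disappears?
They studied two equations in which $u^2$ is accompanied by integral terms of indefinite sign.
The first one has blowing-up solutions \cite{TW14a},
and the second one has global solutions \cite{TW14b}.
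Both equations are nonlocal, so that neither has the form (\ref{IVP}).
\par
In this paper we answer the question for (\ref{IVP}) itself.
The criterion is (\ref{Hor}).
If it fails, then, whatever the other terms are,
the solution with generic data grows to a size independent of $\e$
within time $\exp(C\e^{-2})$.
On the other hand, the other terms can defeat $u^2$ for special data.
Both phenomena are seen in
\begin{equation}
\label{example}
u_{tt}-\Delta u=u^2-u_t^2
\end{equation}
with data supported in the unit ball.
All radially symmetric data give global small solutions,
while no data in a certain open dense set do.
\par
The mechanism is the following.
The integral of $H[u]$ per unit solid angle evolves in the slow time $\e^2\log t$
according to a nonlocal equation on the unit sphere $\Sp$.
The terms other than $u^2$ enter only through its initial value,
which they can make negative.
Negative constants give global solutions of this equation,
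but the initial values with this property form a very thin set.
The main difficulty is to return from the blow-up on the sphere to (\ref{IVP}).
The asymptotic analysis breaks down while $u$ is still exponentially small,
and $H$ has no sign.
We overcome this by an estimate which holds for any solution
remaining in a fixed neighborhood of zero.
It shows that such a solution has low frequency deep inside the light cone,
so that $u^2$ dominates the other terms there.
\par
The use of a slow-time equation built on the radiation field goes back to
John \cite{J87} and H\"ormander (see \cite{H97}) for quasilinear equations in lower dimensions.
Limits of rescaled lifespans for $\Box u=u^2$ in dimensions up to three
were found by Lindblad \cite{L90a}.
Our existence proofs combine weighted $L^\infty$ estimates in the manner of John \cite{J79}
with the vector fields of Klainerman \cite{Kl85}.
\par
The plan of the paper is as follows.
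The theorems are stated in section 2.
Linear estimates are given in section 3, and {\it a priori} estimates in section 4.
The equation on the sphere is derived in section 5,
and global existence is proved in section 6.
The upper bound of the lifespan is obtained in section 7,
for which the interior estimate of section 8 is needed.
The last section treats generic data and completes the proof of the criterion.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Main results}
The general theory assumes nothing on $H$ away from $\wh\lambda=0$.
Accordingly, for small $\delta>0$ we define the lifespan by
\[
\begin{array}{ll}
T_\delta(\e)=\sup\{T>0\ :&\mbox{(\ref{IVP}) has a smooth solution in $\R^4\times[0,T]$}\\
&\mbox{with $|(u,Du,D_xDu)|\le\delta$}\}.
\end{array}
\]
This is the usual lifespan when $H$ is given only in the ball $|\wh\lambda|\le\delta$.
The number $\delta$ does not depend on $\e$.
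\begin{rem}
A criterion in terms of the Taylor expansion of $H$ has to be formulated in this way.
The function $H=\sin^2u$ has the same quadratic part as $u^2$,
but it is bounded with all its derivatives and every solution is global.
What happens after $T_\delta(\e)$ depends on $H$ in the large,
and we make no claim about it.
\end{rem}
\par
For $k>0$, let ${\cal D}_k$ be the space of pairs $(f,g)$ of real smooth functions
supported in $\{|x|\le k\}$, with the $C^\infty$ topology.
Our main result is the following.
\begin{thm}
\label{thm:criterion}
Assume that $\p_u^2H(0)\neq0$.
Then there exists $\delta_0=\delta_0(H)>0$ with the following property.
For every $k>0$, there is an open dense subset of ${\cal D}_k$ on which
$\lim_{\e\to+0}\e^2\log T_\delta(\e)$ exists and is finite and positive
for $0<\delta\le\delta_0$.
\end{thm}
Together with H\"ormander's theorem, this gives the criterion:
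{\it for small $\delta$, one has $T_\delta(\e)=\infty$ for all data and
all $\e\le\e_0(H,f,g,\delta)$ if and only if $\p_u^2H(0)=0$.}
\par
To describe the dependence on the data, let $Q$ be the quadratic part of $H$,
and set $h=\p_u^2H(0)/2$.
For $\rho>0$ and $\omega\in\Sp$ we put $\wh\omega=(1,-\omega)$ and
\begin{equation}
\label{p}
\begin{split}
p(\rho,\omega)&=Q\bigl(1;0;(-\rho^2\wh\omega_a\wh\omega_b)\bigr)+Q(0;\rho\wh\omega;0)\\
&=p_0+p_1(\omega)\rho^2+p_2(\omega)\rho^4,
\end{split}
\end{equation}
where $p_0=h$ and $p_1,p_2$ are polynomials.
With $\wh f(\xi)=\int e^{-ix\cdot\xi}f(x)dx$, define
\begin{equation}
\label{m0}
m_0(\omega)=\frac1{32\pi^4}\int_0^\infty
p(\rho,\omega)\,|\rho\wh f(\rho\omega)+i\wh g(\rho\omega)|^2\rho\,d\rho.
\end{equation}
If the equation is invariant under rotations of $x$ and the data are radially symmetric,
then $m_0$ is a constant.
\begin{thm}
\label{thm:global}
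Assume that the equation in (\ref{IVP}) is invariant under rotations of $x$,
that $f,g$ are radially symmetric, and that $hm_0<0$.
Then, for every small $\delta>0$, there exists $\e_0=\e_0(H,f,g,\delta)>0$ such that
$T_\delta(\e)=\infty$ for $0<\e\le\e_0$.
\end{thm}
\begin{rem}
For (\ref{example}) we have $p=1-\rho^2$, and for radially symmetric data
\[
4\pi^2m_0=\|f\|_{L^2}^2+\||\nabla|^{-1}g\|_{L^2}^2-\|\nabla f\|_{L^2}^2-\|g\|_{L^2}^2.
\]
Hardy's inequality $\|f/|x|\|_{L^2}\le\|\nabla f\|_{L^2}$ and its dual
$\||\nabla|^{-1}g\|_{L^2}\le\||x|g\|_{L^2}$ show that $m_0<0$
for all nonzero such data in ${\cal D}_1$.
Hence the open dense set in Theorem \ref{thm:criterion}
cannot be replaced by the set of all nonzero data.
\end{rem}
\par
Let $P=(1-\Delta_{\Sp})^{1/2}$.
It acts on spherical harmonics of degree $l$ as multiplication by $l+1$.
We consider the ordinary differential equation
\begin{equation}
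\label{reduced}
\p_sm=\frac h2(P^{-1}m)^2,\quad m(0)=m_0
\end{equation}
in the algebra $X=H^2(\Sp)$,
and denote its maximal existence time by $s_*\in(0,\infty]$.
\begin{thm}
\label{thm:limit}
Assume that $h\neq0$. Then there exists $\delta_0=\delta_0(H)>0$ such that
\[
\lim_{\e\to+0}\e^2\log T_\delta(\e)=s_*
\]
for all $f,g\in C_0^\infty(\R^4)$ and $0<\delta\le\delta_0$.
\end{thm}
The criterion rests on the upper bound in this theorem.
Theorem \ref{thm:criterion} follows once we know that $s_*<\infty$ on an open dense set.
\begin{rem}
By Lemma \ref{lem:sign} below, $s_*<\infty$ whenever $hm_0$ is positive somewhere.
This covers all nonzero data if $hp\ge0$.
In the radially symmetric case, $s_*=2/(hm_0)$ if $hm_0>0$,
so that the sign in Theorem \ref{thm:global} cannot be reversed.
For data with $s_*=\infty$ which are not covered by Theorem \ref{thm:global},
we do not decide whether $T_\delta(\e)$ is finite.
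\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Estimates of the linear part}
Replacing $u$ by $hu$ changes $m$ into $hm$ and preserves $s_*$.
Hence we assume from now on that $h=1$, and write
\[
H[u]=u^2+B[u].
\]
Let $(f,g)\in{\cal D}_k$. We move the initial time to $t_0=k+1$ and set
\[
x=r\omega,\quad q=t-r,\quad W=\frac1{r\sqrt{tq}}.
\]
We use the standard local existence, uniqueness, continuation and finite propagation
theorems for small smooth solutions; see \cite[Chapter 6]{H97} and \cite{J90}.
In particular, our solutions are supported in $\{q\ge1\}$, where
\begin{equation}
\label{W}
t^{-3/2}q^{-1/2}\le W\le Ct^{-1}(r^{-1}+q^{-1}),\quad r^3W^2\le q^{-1}.
\end{equation}
\par
The symbol $\|\cdot\|$ stands for the norm $\|P^2\cdot\|_{L^2(\Sp)}$ of $X$.
For $U=U(x,t)$, it is applied to $\omega\mapsto U(r\omega,t)$,
so that $\|U\|$ is a function of $(r,t)$.
Let $Z$ run over $\p_a$, $x_i\p_j-x_j\p_i$, $x_i\p_t+t\p_i$ and $t\p_t+x\cdot\nabla$, and put
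\[
|U|_j=\sum_{|\alpha|\le j}|Z^\alpha U|,\quad\|U\|_j=\sum_{|\alpha|\le j}\|Z^\alpha U\|.
\]
Then $|U|_j\le C\|U\|_j\le C\sup_\omega|U|_{j+2}$.
For $U$ supported in $\{q\ge1\}$ we have the well-known inequalities
\begin{gather}
\label{KS}
|DU|_j\le Cq^{-1}|U|_{j+1},\quad
|U|_j\le Ct^{-3/2}q^{-1/2}\bigl\||U|_{j+3}\bigr\|_{L^2(\R^4)},\\
\label{Hardy}
\|(r^{-1}+q^{-1})U\|_{L^2(\R^4)}\le C\|\nabla U\|_{L^2(\R^4)}.
\end{gather}
See \cite[Chapter 6]{H97} and \cite{L90b}.
A free wave $U$ with data in ${\cal D}_k$ satisfies
\begin{equation}
\label{free}
\|U\|_j\le C(tq)^{-3/2}\le CWq^{-1},
\end{equation}
where $C$ is controlled by finitely many derivatives of the data \cite[Section 6.2]{H97}.
\par
Let $u^0$ be the free wave with data $(f,g)$.
By stationary phase, the function $r^{3/2}(\p^\alpha u^0)(r\omega,t_0+r+\sigma)$
tends to $\wh\omega^\alpha\p_\sigma^{|\alpha|}{\cal F}(\sigma,\omega)$ as $r\to\infty$, where
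\[
{\cal F}(\sigma,\omega)=\mbox{Re}\left\{\frac{e^{-3\pi i/4}}{(2\pi)^{5/2}}
\int_0^\infty e^{-i\rho\sigma}\bigl(\rho\wh f(\rho\omega)+i\wh g(\rho\omega)\bigr)
\rho^{1/2}d\rho\right\}
\]
is Friedlander's radiation field. Therefore Plancherel's theorem gives
\begin{equation}
\label{m0rad}
m_0(\omega)=\int_1^\infty\lim_{r\to\infty}r^3Q[u^0](r\omega,r+\sigma)\,d\sigma.
\end{equation}
\par
Next, let $F$ be smooth for $t\ge t_0$, supported in $\{q\ge1\}$,
and extended by zero to $t<t_0$.
We denote by $LF$ the solution of $\Box U=F$ with zero data, and put
\begin{equation}
\label{G}
G(\sigma,\lambda)=\lambda^3F(\lambda\,\cdot\,,\sigma+\lambda)\in X.
\end{equation}
The following formula has no derivative loss.
We agree that $y_+^{-1/2}=0$ for $y\le0$.
\begin{lem}
\label{lem:rep}
Set
\[
\ell(\varphi)=\frac{(t-\sigma)^2-r^2}{2(t-\sigma-r\cos\varphi)},\quad
K=\left(1-\frac\lambda{\ell(\varphi)}\right)_+^{-1/2}
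-\left(1-\frac\lambda{\ell(\pi)}\right)_+^{-1/2}.
\]
Then
\begin{equation}
\label{rep}
LF=\frac1{2\pi r}\int_1^q\frac{d\sigma}{\sqrt{(t-\sigma)^2-r^2}}
\int_{-\pi}^\pi d\varphi\,\cos(\varphi P)\int_0^\infty KG(\sigma,\lambda)\frac{d\lambda}\lambda.
\end{equation}
\end{lem}
\pf
It suffices to treat $F=F_0(r,t)Y(\omega)$ with $PY=\nu Y$.
Then $LF=U_0(r,t)Y(\omega)$, and $rU_0e^{i\nu\varphi}$ solves
the two dimensional wave equation, in polar coordinates $(r,\varphi)$,
with the source $rF_0e^{i\nu\varphi}$.
We apply Poisson's formula, writing the source point as $\lambda e^{i\varphi}$
and the source time as $\sigma+\lambda$. Since
\[
(t-\sigma-\lambda)^2-|r-\lambda e^{i\varphi}|^2
=\{(t-\sigma)^2-r^2\}\left(1-\frac\lambda{\ell(\varphi)}\right),
\]
we get (\ref{rep}) with the first term of $K$ only.
The second term is independent of $\varphi$,
and contributes nothing because $\nu$ is a positive integer.
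\qed
\par
We also use (\ref{rep}) to define $LF$ when $F$ is cut off sharply in $q$. Put
\[
\Lambda=\log\frac{\ell(\varphi)}{\ell(\pi)}
=\log\frac{t-\sigma+r}{t-\sigma-r\cos\varphi}\le\log\frac2{1-\cos\varphi}.
\]
Frullani's formula, and the fact that $K$ is positive only for
$\ell(\pi)\le\lambda<\ell(\varphi)$, yield
\begin{equation}
\label{K}
\int_0^\infty K\frac{d\lambda}\lambda=\Lambda,\quad
\int_0^\infty|K|\frac{d\lambda}\lambda
\le2\int_{e^{-\Lambda}}^1\frac{dy}{y\sqrt{1-y}}\le C(\Lambda+\sqrt\Lambda).
\end{equation}
\begin{lem}{\rm\bf(Basic estimate)}
\label{lem:basic}
Let $0\le\kappa\le1/4$, and let $b\ge0$ vanish on $(0,1)$.
If $r^3\|F\|\le t^\kappa b(q)/q$, then
\[
\|LF\|\le CWq^\kappa\left(\int_1^qb(\sigma)\frac{d\sigma}\sigma
+\sup_{q/2\le\sigma\le q}b(\sigma)\right).
\]
\end{lem}
\pf
On the support of $K$ we have $\sigma+\lambda\le qe^\Lambda$.
Moreover $\Lambda\le4r/(t-\sigma)$ if $2r\le t-\sigma$. Hence
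\[
\int_{-\pi}^\pi e^{\kappa\Lambda}(\Lambda+\sqrt\Lambda)d\varphi\le C\sqrt{\frac r{t-\sigma}}
\]
in all cases, and (\ref{rep}) and (\ref{K}) give
\[
\|LF\|\le Cq^\kappa\int_1^q\frac{b(\sigma)}\sigma\cdot
\frac{1}{\sqrt r\,(r+q-\sigma)\sqrt{q-\sigma}}\,d\sigma.
\]
The second factor is at most $CW$ for $\sigma\le q/2$.
Its integral over $[q/2,q]$ equals $2r^{-1}\arctan\sqrt{q/(2r)}$,
which is at most $CqW$.
\qed
\par
Finally we introduce the operator on $X$
\begin{equation}
\label{U}
{\cal U}(r,t)=\frac{z^PP^{-1}}{r\sqrt{t^2-r^2}},\quad
z=z(r,t)=\frac r{t+\sqrt{t^2-r^2}}.
\end{equation}
Up to a term independent of $\varphi$, the function $\Lambda$ equals
$2\sum_{\nu\ge1}\nu^{-1}z^\nu\cos\nu\varphi$ with $z=z(r,t-\sigma)$. Thus
\begin{equation}
\label{KU}
\frac1{2\pi r\sqrt{(t-\sigma)^2-r^2}}\int_{-\pi}^\pi d\varphi\,\cos(\varphi P)
\int_0^\infty K\frac{d\lambda}\lambda={\cal U}(r,t-\sigma).
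\end{equation}
Since $\p_tz=-z/\sqrt{t^2-r^2}$, the operator norms satisfy
\begin{equation}
\label{Ubound}
\|{\cal U}\|\le W,\quad\|\p_t{\cal U}\|\le2Wq^{-1},\quad
\|(1-z^P)P^{-1}\|\le1-z\le C\sqrt{q/t}.
\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A priori estimates}
For the upper bound of the lifespan,
we shall need to follow the solution near the light cone for longer than in the interior.
For this reason we truncate the equation.
Fix a smooth function $\chi$ with $0\le\chi\le1$,
$\chi=1$ on $(-\infty,4]$ and $\chi=0$ on $[5,\infty)$.
For $R\ge t_0$, put
\[
\psi=\frac{t-\sqrt{r^2+R^2}}R,\quad\chi_R=\chi(\psi),
\]
and put $\chi_\infty=1$.
Since $q/R-1\le\psi\le q/R$, we have $\chi_R=1$ for $q\le4R$ and $\chi_R=0$ for $q\ge6R$.
When $R=1$, the polynomials in $\psi$, $x/\sqrt{r^2+1}$ and $1/\sqrt{r^2+1}$
are preserved by every $Z$. By scaling, it follows that $|\chi_R|_j\le C_j$ uniformly in $R$.
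Also $|(\p_t+\p_r)\chi_R|\le Cq/r^2$. We consider
\begin{equation}
\label{trunc}
\Box u=\chi_RH[u],\quad(u,u_t)|_{t=t_0}=\e(f,g).
\end{equation}
All constants in this section are independent of $\e$, $R$ and $T$.
\begin{prop}
\label{prop:apriori}
Let $0<\gamma\le1/20$, and let $\e$ be small depending on $\gamma$.
Suppose that a smooth solution of (\ref{trunc}) on $[t_0,T)$ satisfies $\|u\|\le\e^{3/4}W$. Then
\begin{gather}
\label{ap1}
\|u-\e u^0\|_{34}\le C\e^{3/2}Wq^\gamma,\quad
|u|_{27}\le C\e t^{-3/2}q^{-1/2+\gamma},\\
\label{ap2}
r^3\|B[u]\|\le C_0\e^2q^{-3/2},
\end{gather}
where $C$ may depend on $\gamma$ but $C_0$ does not.
If $T<\infty$, the solution extends beyond $T$.
\end{prop}
\pf
Let $\beta=\gamma/68$, and set $\gamma_j=j\beta$ for $j\le30$
and $\gamma_j=2j\beta$ for $31\le j\le34$.
Note that $\gamma_i+\gamma_{j-i}\le\gamma_j\le\gamma$.
By continuity, we may assume that
\begin{equation}
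\label{boot}
\|u\|_j\le\e^{3/4}Wq^{\gamma_j}\quad(0\le j\le34),
\end{equation}
provided that we improve it for $j\ge1$.
It implies $\||u|_{30}\|_{L^2(\R^4)}\le C\e^{3/4}t^\gamma$, so that by (\ref{KS})
\begin{equation}
\label{low}
|u|_{27}\le C\e^{3/4}t^{-5/4}\le q^{-1}.
\end{equation}
Every quadratic term of $B$ contains a derivative of $u$.
Using (\ref{KS}) for these terms and (\ref{low}) for the cubic remainder, we get
\begin{equation}
\label{B}
|B[u]|_j\le C|u|_{[j/2]+2}\left(|Du|_{j+1}+q^{-1}|u|_j\right)\quad(j\le40),
\end{equation}
with $C$ independent of $\gamma$.
\par
Let $E_j(t)=\||Du|_j\|_{L^2(\R^4)}$ and $H_{ab}=\p H/\p\lambda_{ab}$.
For $|\alpha|\le j$ and $1\le j\le40$, the same computation gives
\[
\begin{split}
&\Bigl|\Bigl(\Box-\chi_R\sum H_{ab}[u]\p_a\p_b\Bigr)Z^\alpha u\Bigr|\\
&\qquad\le C|u|_{22}\left(|Du|_j+q^{-1}|u|_j\right)+C\sum_{i\le j/2}|u|_i|u|_{j-i}.
\end{split}
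\]
By (\ref{low}), the coefficients $\chi_RH_{ab}[u]$ and their first derivatives
are $O(\e^{3/4}t^{-5/4})$.
In the last sum, $|u|_i\le C\e^{3/4}t^{-1+i\beta}(r^{-1}+q^{-1})$ by (\ref{W}) and (\ref{boot}).
The energy inequality and (\ref{Hardy}) now yield
\[
E_j(t)\le C\e+C\e^{3/4}\sum_{i\le j/2}\int_{t_0}^t\tau^{-1+i\beta}E_{j-i}(\tau)d\tau.
\]
Taking the supremum of $t^{-j\beta}E_j(t)$ over $1\le j\le40$ and over compact time intervals,
we obtain $E_j\le C\e t^{j\beta}$.
By (\ref{KS}) and an integration in $r$ from $q=1$,
\[
|Du|_{37}+q^{-1}|u|_{36}\le C\e t^{40\beta}W.
\]
Therefore (\ref{W}), (\ref{KS}), (\ref{boot}) and (\ref{B}) give
\begin{gather*}
r^3\|u^2\|_j\le C\e^{3/2}q^{-1+\gamma_j},\quad
r^3\|B[u]\|_{30}\le C\e^{3/2}q^{-2+2\gamma},\\
r^3\|B[u]\|_{34}\le C\e^{3/2}t^{40\beta}q^{-1+20\beta}.
\end{gather*}
The function $\Box Z^\alpha(u-\e u^0)$ is a linear combination of
$Z^{\alpha'}(\chi_RH[u])$ with $|\alpha'|\le|\alpha|$,
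and the data of $Z^\alpha(u-\e u^0)$ are $O(\e^2)$ in ${\cal D}_k$.
Since $60\beta\le\gamma_{31}$, Lemma \ref{lem:basic} and (\ref{free}) show that
\[
\|u-\e u^0\|_j\le C\e^{3/2}Wq^{\gamma_j}\quad(1\le j\le34).
\]
For small $\e$ this gives $\|u\|_j\le C'\e Wq^{\gamma_j}$ with $C'$ independent of $\gamma$,
which improves (\ref{boot}).
The second estimate in (\ref{ap1}) follows directly for $r\ge t/2$,
and from (\ref{KS}) for $r\le t/2$.
Estimate (\ref{ap2}) follows from (\ref{B}) with $j=2$.
Finally, (\ref{low}) and the bound of $E_{40}$ allow us to continue the solution.
\qed
\par
From now on, $G$ is the function (\ref{G}) for $F=\chi_RH[u]$.
The next lemma says that it settles down along outgoing rays.
\begin{lem}
\label{lem:ray}
Under the assumptions of Proposition \ref{prop:apriori}, we have
\[
\|G(\sigma,\lambda)\|\le C\e^2\sigma^{-1+2\gamma},\quad
\|G(\sigma,\lambda)-G(\sigma,\lambda')\|\le C\e^2\sigma^{-1/2+3\gamma}\lambda^{-1/2}
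\]
for $0<\lambda\le\lambda'<T-\sigma$.
\end{lem}
\pf
The first estimate follows from (\ref{ap1}),
and it implies the second one when $\lambda\le t_0\sigma$.
In the region $r\ge t_0q$, the functions $U=Z^\alpha u$ with $|\alpha|\le4$ satisfy
\[
(\p_t-\p_r)(\p_t+\p_r)(r^{3/2}U)
=r^{3/2}\Box U+r^{-1/2}\Bigl(\Delta_{\Sp}-\frac34\Bigr)U
=O(\e t^{-3/2}q^{-1+2\gamma}).
\]
Integrating from $q=1$ with $t+r$ fixed, we get
$|(\p_t+\p_r)(r^{3/2}U)|\le C\e t^{-3/2}q^{2\gamma}$.
Now $r^3Q[u]$ is a quadratic form in $r^{3/2}\p^\alpha u$ $(|\alpha|\le2)$, and
$r^3\|H[u]-Q[u]\|_1\le C\e^3t^{-3/2}q^{-3/2+3\gamma}$.
Together with the bound of $(\p_t+\p_r)\chi_R$, this gives
\[
\|\p_\lambda G(\sigma,\lambda)\|\le C\e^2\lambda^{-3/2}\sigma^{-1/2+3\gamma}
\quad\mbox{for}\ \lambda\ge t_0\sigma.
\]
It remains to integrate in $\lambda$.
\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Reduction to the equation on the sphere}
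For a solution of (\ref{trunc}), we define
\[
\mu(t)=\int_0^\infty(\chi_RH[u])(r\,\cdot\,,t)\,r^3dr=\int_1^tG(\sigma,t-\sigma)d\sigma\in X.
\]
We also set
\[
\theta(t)=\frac1{\e^{-2}+\log t},\quad t_\e=e^{1/\e}.
\]
Note that $\int_t^\infty\theta(\sigma)^2d\sigma/\sigma=\theta(t)$.
The errors in the next proposition are small relative to $\theta$ for all time.
This is essential for global existence.
\begin{prop}
\label{prop:reduce}
Let $A\ge1$ and $t_\e\le R\le\infty$.
Suppose that a smooth solution of (\ref{trunc}) on $[t_0,T)$ satisfies
\begin{equation}
\label{hyp}
\|u-\e u^0\|\le A\theta(q)W,\quad\|\mu(t)\|\le A\theta(t).
\end{equation}
If $\e$ is small depending on $A$, then the following statements hold for times less than $T$.
\begin{enumerate}
\item[{\rm(a)}]
$\|u-\e u^0\|\le C_1\e^2W$ for $q\le t_\e$, and $\|\mu(t)\|\le C_1\e^2$ for $t\le t_\e$,
where $C_1$ is independent of $A$.
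\item[{\rm(b)}]
$\mu(t_\e)=\e^2(m_0+o(1))$.
\item[{\rm(c)}]
$u-\e u^0={\cal U}(r,t)\mu(q)+o(1)\theta(q)W$ for $q\ge t_\e$.
\item[{\rm(d)}]
For $t_\e\le t_1\le t_2$,
\[
\mu(t_2)=\mu(t_1)+\frac12\int_{t_1}^{t_2}{\bf 1}_{\{\sigma\le R\}}
(P^{-1}\mu(\sigma))^2\frac{d\sigma}\sigma+o(1)\theta(t_1).
\]
\end{enumerate}
Here $o(1)$ tends to zero in $X$ as $\e\to0$ for fixed $A$,
uniformly in $R$, $T$ and all the variables.
\end{prop}
\pf
By (\ref{free}) and (\ref{hyp}), Proposition \ref{prop:apriori} applies with any fixed $\gamma$
when $\e$ is small. From (\ref{hyp}) and (\ref{ap2}) we get
\begin{equation}
\label{Gbound}
\|G(\sigma,\lambda)\|\le C_2\left(A^2\theta(\sigma)^2+\e^2\sigma^{-1/2}\right)\sigma^{-1},
\end{equation}
with $C_2$ independent of $A$ and $\gamma$.
Since $u-\e u^0=L(\chi_RH[u])$ and $A^2\e^4\log t_\e=A^2\e^3$,
statement (a) follows from Lemma \ref{lem:basic}.
\par
By (\ref{ap1}), $\e^{-2}G(\sigma,\lambda)$ tends to
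$\lambda^3Q[u^0](\lambda\,\cdot\,,\sigma+\lambda)$ in $X$ for fixed $\sigma$ and $\lambda\ge t_0$.
By Lemma \ref{lem:ray}, $\e^{-2}G(\sigma,t_\e-\sigma)$ then converges boundedly
to the integrand of (\ref{m0rad}).
Its integral over $\sigma_0\le\sigma\le t_\e$ is $O(A^2\e+\sigma_0^{-1/2})$ by (\ref{Gbound}).
Letting $\e\to0$ and then $\sigma_0\to\infty$, we obtain (b).
\par
To prove (c), fix $0<\eta\le1/2$, take $\gamma=\eta/12$, and put $q'=q^{1-\eta}$.
For $q\ge t_\e$ we have $q'\le q/2$ and $\theta(q')\le2\theta(q)$,
and any fixed negative power of $q$ is $o(1)\theta(q)$.
Hence (\ref{Gbound}) gives
\begin{equation}
\label{near}
\int_{q'}^q\sup_\lambda\|G(\sigma,\lambda)\|d\sigma\le(CA^2\eta+o(1))\theta(q),
\end{equation}
with $C$ independent of $\eta$.
By Lemma \ref{lem:basic}, the part $q'\le\sigma\le q$ of (\ref{rep})
obeys the same bound multiplied by $W$.
\par
In the part $\sigma\le q'$, we replace $G(\sigma,\lambda)$ by $G(\sigma,q-\sigma)$.
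Here $\ell(\pi)\ge q/4$, so that $|K|\le C\lambda/q$ for $\lambda\le q/8$.
With (\ref{K}), this gives
\[
\int_{-\pi}^\pi d\varphi\int_0^\infty|K|\min(\lambda,q)^{-1/2}\frac{d\lambda}\lambda\le Cq^{-1/2}.
\]
By Lemma \ref{lem:ray}, the error of the replacement is at most
\begin{equation}
\label{far}
C\e^2Wq^{-1/2}\int_1^{q'}\sigma^{-1/2+3\gamma}d\sigma\le C\e^2Wq^{-\eta/4}.
\end{equation}
By (\ref{KU}), what remains is $\int_1^{q'}{\cal U}(r,t-\sigma)G(\sigma,q-\sigma)d\sigma$.
Replacing ${\cal U}(r,t-\sigma)$ by ${\cal U}(r,t)$ costs $C\e^2Wq^{-\eta+2\gamma}$,
by (\ref{Ubound}) and Lemma \ref{lem:ray}.
Extending the integral up to $q$ by (\ref{near}), we arrive at ${\cal U}(r,t)\mu(q)$.
The total error is $(CA^2\eta+o(1))\theta(q)W$.
Since $\eta$ is arbitrary, (c) follows.
\par
For (d), we split the integrals defining $\mu(t_1)$ and $\mu(t_2)$ at $t_1^{1-\eta}$ and $t_1$.
As in (\ref{far}), the parts $\sigma\le t_1^{1-\eta}$ differ by $O(\e^2t_1^{-\eta/4})$.
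The parts $t_1^{1-\eta}\le\sigma\le t_1$ are estimated by (\ref{near}). Thus
\[
\mu(t_2)-\mu(t_1)=\int_{t_1}^{t_2}G(\sigma,t_2-\sigma)d\sigma+o(1)\theta(t_1).
\]
In this integral, $B[u]$ contributes $O(\e^2t_1^{-1/2})$ by (\ref{ap2}).
At $(r,t)=(t_2-\sigma,t_2)$, statement (c), (\ref{free}) and (\ref{Ubound}) give
\[
\begin{split}
r^3u^2&=\frac r{\sigma(t_2+r)}\bigl(z^PP^{-1}\mu(\sigma)\bigr)^2
+o(1)\frac{\theta(\sigma)^2}\sigma\\
&=\frac{(P^{-1}\mu(\sigma))^2}{2\sigma}
+\left\{o(1)+O\bigl(A^2\sqrt{\sigma/t_2}\bigr)\right\}\frac{\theta(\sigma)^2}\sigma.
\end{split}
\]
The integral of the last term is $o(1)\theta(t_1)+O(A^2\theta(t_1)^2)$.
Replacing $\chi_R$ by ${\bf 1}_{\{\sigma\le R\}}$ affects only $R\le\sigma\le6R$,
and costs $O(A^2\theta(t_1)^2)$.
Since $\theta\le\e^2$, (d) is proved.
\qed
\par
We enlarge $C_1$ if necessary, so that $\|\mu(t_0)\|\le C_1\e^2$ holds without any hypothesis.
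In order to construct a solution satisfying (\ref{hyp}) on a given interval,
it is then enough to take $A\ge2C_1$ and to deduce from (\ref{hyp})
the same inequalities with $A/2$ in place of $A$.
Indeed, Proposition \ref{prop:apriori} then continues the solution,
and (\ref{hyp}) persists by continuity.
\begin{prop}
\label{prop:trunc}
Let $0<s_1<s_*$, $s_2\ge s_1$, $R=\exp(s_1\e^{-2})$ and $T=\exp(s_2\e^{-2})$.
For small $\e$, (\ref{trunc}) has a solution on $[t_0,T]$
which satisfies (\ref{hyp}) with $A$ independent of $\e$, and
\[
\mu(t)=\e^2(m(s_1)+o(1))\quad\mbox{uniformly for}\ R\le t\le T.
\]
\end{prop}
\pf
On $[1,T]$ we have $\e^2/(1+s_2)\le\theta\le\e^2$. Take
\[
A=2(1+s_2)\Bigl(C_1+1+\sup_{0\le s\le s_1}\|m(s)\|\Bigr).
\]
Under (\ref{hyp}), the function $m_\e(s)=\e^{-2}\mu(\exp(s\e^{-2}))$ is bounded by $A$.
By (b) and (d) it satisfies
\[
m_\e(s)=m_0+\frac12\int_\e^{\min(s,s_1)}(P^{-1}m_\e)^2ds'+o(1)\quad(s\ge\e).
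\]
Gronwall's inequality gives $m_\e(s)=m(\min(s,s_1))+o(1)$.
Now (a), (c) and $\|{\cal U}\|\le W$ yield (\ref{hyp}) with $A/2$.
\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{thm:global}}
We take $R=\infty$.
By uniqueness the solution is radially symmetric.
Hence $\mu(t)$ is a real number and $P^{-1}\mu=\mu$.
Since $m_0<0$, we can choose $0<c_1<c_2$ so that both $-m_0$ and $2$ lie in $(c_1,c_2)$.
Assume (\ref{hyp}) on $[t_0,T)$ with
\[
A=2(2C_1+c_2+2).
\]
\par
We use the variable $y=\e^{-2}+\log t=1/\theta(t)$, and put $N(y)=-y\mu(t)$.
Let $y_0$ correspond to $t_\e$. By Proposition \ref{prop:reduce} (b),
\[
N(y_0)=-m_0+o(1)\in[c_1,c_2].
\]
Suppose that $N_1=N(y_1)\in[c_1,c_2]$ for some $y_1\ge y_0$.
Let $M(\vartheta)$ be the value of $y_1\mu$ at $y=\vartheta y_1$.
It is bounded by $A$, and (d) reads
\[
M(\vartheta)=-N_1+\frac12\int_1^\vartheta M(\vartheta')^2d\vartheta'+o(1).
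\]
By Gronwall's inequality, as long as $t<T$,
\begin{equation}
\label{map}
N(\vartheta y_1)=\frac{2\vartheta N_1}{2+(\vartheta-1)N_1}+o(1)
\quad\mbox{for}\ 1\le\vartheta\le2,
\end{equation}
where $o(1)$ is uniform in $y_1$.
The main term in (\ref{map}) lies between $N_1$ and $2$.
For $\vartheta=2$ it is $4N_1/(2+N_1)$,
and this function maps $[c_1,c_2]$ onto a compact subset of $(c_1,c_2)$.
\par
Therefore, if $\e$ is small independently of $T$,
induction shows that $N(2^ny_0)\in[c_1,c_2]$ for every $n$,
and that $|N(y)|\le c_2+1$ for $y\ge y_0$, as long as $t<T$.
In other words,
\[
|\mu(t)|\le(c_2+1)\theta(t)\quad\mbox{for}\ t_\e\le t<T.
\]
A constant $c$ has norm $\sqrt2\,\pi|c|\le5|c|$ in $X$.
The argument so far is valid for any fixed $A$, so we now replace $A$ by $5A$.
Then (a), (c) and the bound $\theta\ge\e^2/2$ on $[1,t_\e]$
give (\ref{hyp}) with half of this constant.
Hence the solution is global.
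By (\ref{ap1}), it satisfies $|(u,Du,D_xDu)|\le C\e\le\delta$.
\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{thm:limit}}
If $s_2=s_1$ in Proposition \ref{prop:trunc}, then $\chi_R=1$ for $t\le T$.
In view of (\ref{ap1}), this shows that $\liminf\e^2\log T_\delta(\e)\ge s_*$.
It remains to prove the upper bound when $s_*<\infty$.
We need two preparations.
The first one concerns (\ref{reduced}).
\par
We write $a=P^{-1}m$, and denote the inner product of $L^2(\Sp)$ by $\langle\cdot,\cdot\rangle$.
We use the norms $\|b\|_{H^{\pm1/2}}^2=\langle b,P^{\pm1}b\rangle$.
The operator $P^{-1}$ has the positive kernel $(2\pi^2)^{-1}|\omega-\omega'|^{-2}$.
It is bounded between the following spaces on $\Sp$:
\[
L^{3/2}\to H^{1/2}\subset L^3,\quad L^2\to L^6,\quad L^3\to L^8,\quad L^4\to L^\infty.
\]
Splitting the kernel at an arbitrary distance, one also finds that
\begin{equation}
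\label{split}
\|P^{-1}b\|_{L^\infty}\le C\|b\|_{L^\infty}^{1/2}\|b\|_{L^{3/2}}^{1/2}.
\end{equation}
Since $\|a^2\|\le C\|a\|_{L^\infty}\|a\|$,
the solution of (\ref{reduced}) continues as long as $a$ is bounded.
\begin{lem}
\label{lem:mass}
If $s_*<\infty$, then $\int_{\Sp}m(s)dS\to\infty$ as $s\to s_*$.
\end{lem}
\pf
We have to show that $\int_0^{s_*}\|a\|_{L^2}^2ds=\infty$.
From $2\p_sa=P^{-1}a^2$ we get
\[
\|\p_sa\|_{L^6}\le C\|a\|_{L^3}\|a\|_{L^6},\quad
\|\p_sa\|_{L^8}\le C\|a\|_{L^6}^2,\quad
\|\p_sa\|_{L^\infty}\le C\|a\|_{L^8}^2.
\]
Hence $\|a\|_{L^3}$ is unbounded, and so is $n=\|a\|_{H^{1/2}}$.
By uniqueness, $n$ never vanishes.
Put $b=a/n$, $J=\int b^3dS$ and $d\tau=n\,ds$, and denote $d/d\tau$ by a dot.
Using $\langle Pb,\dot b\rangle=0$, we find
\begin{equation}
\label{flow}
2\dot n=Jn,\quad2\dot b=P^{-1}b^2-Jb,\quad\dot J=6\|\dot b\|_{H^{1/2}}^2.
\end{equation}
Thus $J$ is nondecreasing, and it is bounded by Sobolev's inequality.
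Since $n$ is unbounded, $\tau$ ranges over $[0,\infty)$,
and $J\ge c$ and $n\ge e^{c\tau}$ hold for large $\tau$ with some $c>0$.
By (\ref{flow}), $\dot b$ is square integrable and $\ddot b$ is bounded in $H^{1/2}$.
Consequently $\|\dot b\|_{L^3}\to0$ as $\tau\to\infty$.
\par
Let $d>0$ be a small constant. We call $\Gamma>0$ admissible at time $\tau$ if
$\|(|b|-\Gamma)_+\|_{L^3}\le d$. In that case we insert
\[
b^2\le2(|b|-\Gamma)_+^2+2\min(|b|,\Gamma)^2
\]
into $Jb=P^{-1}b^2-2\dot b$.
By (\ref{split}), $P^{-1}\min(|b|,\Gamma)^2\le C\Gamma$.
Hence there is a constant $C_*>1$ such that, for large $\tau$,
\[
\|(|b|-C_*\Gamma)_+\|_{L^3}\le Cd^2+C\|\dot b\|_{L^3}\le d/2.
\]
Given any $l>0$, it follows that $C_*\Gamma$ is admissible throughout $[\tau,\tau+l]$,
provided that $\tau$ is large depending on $l$.
Iterating, we find admissible numbers $\Gamma(\tau)\le C_lC_*^{\tau/l}$.
Since $\|b\|_{L^3}\ge J^{1/3}\ge2d$, we have
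\[
d^3\le\|\min(|b|,\Gamma)\|_{L^3}^3\le\Gamma\|b\|_{L^2}^2.
\]
For large $l$, this gives
$\int\|a\|_{L^2}^2ds=\int n\|b\|_{L^2}^2d\tau=\infty$.
\qed
\par
The second preparation is the following interior estimate,
which is proved in the next section.
In this section and the next, we fix $\eta=10^{-4}$.
\begin{prop}
\label{prop:interior}
There exist positive constants $\delta_1$, $T_1$ and $C$, depending only on $H$,
with the following property.
Let $T\ge T_1$, and let $v$ be smooth in $\R^4\times(-\infty,T]$ and vanish for $|x|\ge t$.
Suppose that $|(v,Dv,D_xDv)|\le\delta_1$, and that $F=\Box v-H[v]$ satisfies
\begin{equation}
\label{Fsmall}
|\nabla^jF|\le T^{-(4+j)(1-\eta)}\quad(0\le j\le10).
\end{equation}
Then $|B[v]|\le CT^{-9/2}$ for $t\le T/2$.
\end{prop}
\par
We take $\delta_0\le\delta_1/2$ so small that the local theory applies
to solutions with $|(u,Du,D_xDu)|\le\delta_0$.
Fix any $s_2>s_*$ with $s_*/s_2>1-\eta/2$.
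Let $s_1<s_*$ satisfy $s_1/s_2\ge1-\eta/2$, and put
\[
R=\exp(s_1\e^{-2}),\quad T=\exp(s_2\e^{-2}),\quad M=\int_{\Sp}m(s_1)dS.
\]
By Lemma \ref{lem:mass}, we can make $M$ as large as we wish by the choice of $s_1$.
Suppose that, for arbitrarily small $\e$,
the solution $u$ of (\ref{IVP}) exists up to time $T$ with $|(u,Du,D_xDu)|\le\delta_0$.
It suffices to derive a contradiction.

\step{[The 1st step] Comparison with the truncated problem.}
Let $\wt u$ be the solution given by Proposition \ref{prop:trunc}.
It satisfies (\ref{ap1}) and (\ref{ap2}) with $\gamma=\eta/2$.
We claim that $u=\wt u$ where $\psi\le3$.
\par
The function $\Psi=\psi-R^{-1}t^{-1/4}$ satisfies
$R\,\p_t\Psi=1+t^{-5/4}/4$ and $R|\nabla\Psi|<1$,
while $H_{ab}[\wt u]=O(\e t^{-5/4})$.
Hence its level surfaces are spacelike for the equation linearized at $\wt u$.
Consider a point where $\Psi$ attains its minimum on the compact set $\mbox{supp}(u-\wt u)$.
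At this point $t\ge4R$, and $u-\wt u$ vanishes on the past side of the level surface.
If the minimum were at most $3$, then $\psi<4$ there,
so that $u$ and $\wt u$ would solve the same equation nearby.
Local uniqueness for the linear hyperbolic equation satisfied by $u-\wt u$
would then give $u=\wt u$ near that point, which is absurd.
This proves the claim.

\step{[The 2nd step] Estimate of the terms other than $u^2$.}
Put $v=\{1-\chi(\psi+3)\}u$.
Then $v=0$ for $\psi\le1$, and $v=u$ for $\psi\ge2$.
Thus $F=\Box v-H[v]$ is supported in $\{1\le\psi\le2\}$.
In this set $u=\wt u$ and $q\ge R$, so that (\ref{KS}) and (\ref{ap1}) give
$|D^ju|\le CR^{-2-j+\gamma}$ for $j\le12$.
Therefore $|\nabla^jF|\le CR^{-4-j+\eta}$ for $j\le10$.
Since $R\ge T^{1-\eta/2}$, the assumptions of Proposition \ref{prop:interior} hold for small $\e$.
Using it for $\psi\ge2$ and (\ref{ap2}) for $\psi\le2$, we obtain
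\begin{equation}
\label{BL1}
\int_{\R^4}|B[u]|dx\le C_3\e^2\quad\mbox{for}\ t_0\le t\le T/2.
\end{equation}
The constant $C_3$, and all the constants in the next step, are independent of $s_1$ and $M$.
\par
Let $I(t)=\int u^2dx$.
By (\ref{Gbound}), the region $R\le q\le6R$ contributes $o(\e^2)$ to the function $\mu$ of $\wt u$.
Hence Proposition \ref{prop:trunc} and (\ref{BL1}) give, for large $M$,
\begin{equation}
\label{Ilow}
I(t)\ge\int_{q\le R}H[u]dx-C_3\e^2\ge\frac M2\e^2\quad\mbox{for}\ R\le t\le T/2.
\end{equation}

\step{[The 3rd step] Iteration.}
We use dilates of the test function of Yordanov and Zhang \cite{YZ06}.
For $\sigma=2^j\ge R$, put
\[
\Phi_j=\sigma^{-2}\int_{\Sp}e^{(x\cdot\omega-t)/\sigma}dS_\omega,\quad
Y_j(t)=\int_{\R^4}u\Phi_jdx,\quad I_j=\min_{\sigma\le t\le2\sigma}I(t).
\]
The function $\Phi_j$ is comparable to $\sigma^{-2}(1+r/\sigma)^{-3/2}e^{-q/\sigma}$.
In particular, $\Phi_j\le C\sigma^{-2}(1+t/\sigma)^{-3/2}$ for $r\le t$,
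and $\Phi_j\ge c\sigma^{-2}$ for $r\le t\le2\sigma$.
Integration by parts gives $Y_j''+2\sigma^{-1}Y_j'=\int H[u]\Phi_jdx$, and so
\[
Y_j(t)=O(\e/\sigma)+\frac\sigma2\int_{t_0}^t\left(1-e^{-2(t-\tau)/\sigma}\right)d\tau
\int_{\R^4}(u^2+B[u])\Phi_jdx.
\]
By (\ref{BL1}) and (\ref{Ilow}), if $M$ is large, then
\begin{equation}
\label{Y}
Y_j(t)\ge2cI_j-C\e^2\ge cI_j\quad\mbox{for}\ 2^{j+2}\le t\le T/2.
\end{equation}
On the other hand, $\Phi_j\le Cr^{-3/2}\sigma^{-1/2}e^{-q/\sigma}$ implies
$\int_{r\le t}\Phi_i\Phi_jdx\le C2^{-|i-j|/2}$.
By Schur's test, $\sum_jY_j(t)^2\le CI(t)$.
Let $j_0$ be the least integer with $2^{j_0}\ge R$.
Combining this with (\ref{Ilow}) and (\ref{Y}), we get the iteration frame
\[
I_n\ge\frac M4\e^2+c_0\sum_{j_0\le j\le n-2}I_j^2
\quad\mbox{for}\ n\ge j_0,\ 2^{n+2}\le T.
\]
\par
Define $\xi_0=c_0M\e^2/4$ and $\xi_{i+1}=\xi_i+\xi_i^2$.
By induction, $c_0I_{j_0+2i}\ge\xi_i$ for $0\le i\le(s_2-s_*)/(2\e^2)$.
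Starting from $\xi_i$, the sequence doubles within $1+1/\xi_i$ steps.
Hence it exceeds $2$ after at most $C/(M\e^2)$ steps,
and it exceeds $2^{2^{[1/\e]}}$ after $[1/\e]$ further steps.
We now fix $s_1$ so that $M$ also satisfies $C/M<(s_2-s_*)/4$.
Then all these steps are available for small $\e$.
This contradicts the trivial bound
$I(t)\le C\delta_0^2T^4=C\delta_0^2\exp(4s_2\e^{-2})$.
Since $s_2$ can be taken arbitrarily close to $s_*$, Theorem \ref{thm:limit} follows.
\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Interior estimate}
In this section we prove Proposition \ref{prop:interior}.
The idea is that a solution which survives for a further time $\tau$
cannot be much larger than $\tau^{-2}$.
Bounds of this type were obtained by Merle and Zaag \cite{MZ03}
for the blow-up rate of semilinear wave equations.
The combination of the energy identity and the virial identity used below
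goes back to Levine \cite{Le74}.
\par
Let $\tau_0$ be a large constant to be chosen depending only on $H$.
We take $\delta_1=\tau_0^{-3}$ and $T_1=\tau_0$.
All constants $C$ below depend only on $H$, and not on $\tau_0$.
For $0\le T'\le T$ and $t\le T'$, we put
\[
\tau=T'-t+\tau_0,\quad
[U]_j=\sup_{x_0\in\R^4}\sum_{i\le j}\tau^i\|\nabla^iU(\cdot,t)\|_{L^2(|x-x_0|\le2\tau)}.
\]
With $\kappa=1/50$, we shall prove that
\begin{equation}
\label{boot2}
|v|\le\tau^{-2+\kappa},\quad\tau[Dv]_{10}\le\tau^{1/4}\quad\mbox{for all}\ t\le T'.
\end{equation}
This is trivial for $T'=0$.
By continuity in $T'$, it suffices to assume (\ref{boot2})
and to improve both bounds by the factor $1/2$.
\par
Sobolev's inequality and (\ref{boot2}) give
$|\nabla^jDv|\le C\tau^{-3-j+1/4}$ for $j\le7$.
Each term of $B$ either contains a derivative of $v$ or is at least cubic. Hence
\begin{equation}
\label{Bv}
|B[v]|+\tau|\nabla B[v]|\le C\tau^{-9/2}.
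\end{equation}
For $T'=T$, this is the conclusion of the proposition.
Since $\tau\le2T$ for $t\ge0$, (\ref{Fsmall}) implies
$|\nabla^jF|\le C\tau^{-(4+j)(1-\eta)}$. Thus
\begin{equation}
\label{semi}
\Box v=v^2+e,\quad|e|\le C\tau^{-4+4\eta},\quad|\nabla e|\le C\tau^{-5+5\eta},
\end{equation}
where $e=B[v]+F$.

\step{[The 1st step] Higher derivatives.}
We apply $\nabla^j$ with $j\le10$ to the equation,
and estimate the result in $L^2(|x-x_0|\le2\tau)$.
In $\nabla^jB[v]-\sum H_{ab}[v]\p_a\p_b\nabla^jv$,
no factor has more derivatives than $\nabla^{10}Dv$.
We estimate the factor of highest order in $L^2$ by (\ref{boot2}), and the others pointwise.
This gives the bound $C\tau^{-5/2-j}$.
By Moser's product estimate, the norm of $\nabla^j(v^2)$ is at most $C\tau^{-2+\kappa-j}[v]_j$.
Therefore
\[
\Bigl\|\Bigl(\Box-\sum H_{ab}[v]\p_a\p_b\Bigr)\nabla^jv\Bigr\|_{L^2(|x-x_0|\le2\tau)}
\le C\tau^{-2-j}\left(\tau^\kappa[v]_j+\tau^{(4+j)\eta}\right).
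\]
The coefficients $H_{ab}[v]$ and their first derivatives are $O(\tau^{-3/2})$;
here $v_{tt}$ and $\nabla v_{tt}$ are estimated by (\ref{semi}).
So the energy inequality holds in the cones $\{|x-x_0|\le2\tau\}$ with a uniform constant.
Starting from $[v]_0\le C\tau^\kappa$, we obtain by induction
\begin{equation}
\label{rough}
[v]_{j+1}+\tau[Dv]_j\le C\tau^{(j+2)\kappa}\quad(0\le j\le10).
\end{equation}
Since $12\kappa<1/4$, the second bound in (\ref{boot2}) is improved if $\tau_0$ is large.

\step{[The 2nd step] Space-time integrals.}
For $l\ge\tau_0$, let $\Sigma=\Sigma(x_0,l)=\{l\le\tau\le2l,\ |x-x_0|\le4l\}$. We claim that
\begin{equation}
\label{st}
\iint_\Sigma v^2dxdt\le Cl^{1+4\eta},\quad\iint_\Sigma|Dv|^2dxdt\le Cl^{-1+8\eta}.
\end{equation}
For $l\le2\tau_0$, both follow from $|v|,|Dv|\le\tau_0^{-3}$.
Let $l\ge2\tau_0$.
Take a smooth cut-off function $\zeta\ge0$ at scale $l$,
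equal to $1$ on $\Sigma$ and supported in $\{l/2<\tau<3l,\ |x-x_0|<5l\}$.
Multiplying (\ref{semi}) by $\zeta^4$, we get
\[
\iint\zeta^4v^2dxdt\le Cl^{-2}\iint\zeta^2|v|dxdt+Cl^{1+4\eta}.
\]
Schwarz's inequality gives the first bound in (\ref{st}).
\par
For the second one, we eliminate $v^3$ from the energy identity by means of
$v^3=\frac12\Box(v^2)-v_t^2+|\nabla v|^2-ve$. The result is
\begin{equation}
\label{identity}
\p_t\left(\frac56v_t^2+\frac16|\nabla v|^2-\frac16\Box(v^2)+\frac13ve\right)
-\nabla\cdot(v_t\nabla v)=v_te.
\end{equation}
Let $\phi=\zeta_1(\tau/l)\zeta_2(|x-x_0|/\tau)$ with smooth $\zeta_1,\zeta_2$.
Here $\zeta_1$ is nondecreasing, equals $0$ on $(-\infty,1/2]$ and $1$ on $[3,\infty)$,
and has a positive derivative on $[1,2]$.
The function $\zeta_2$ is nonincreasing, and equals $1$ on $[0,4]$ and $0$ on $[5,\infty)$.
Then $|D^j\phi|\le C\tau^{-j}$ and $-\phi_t\ge4|\nabla\phi|$ everywhere,
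and $-\phi_t\ge c/l$ on $\Sigma$.
In particular, $|v_t\nabla v\cdot\nabla\phi|\le|\phi_t||Dv|^2/8$.
Multiplying (\ref{identity}) by $\phi$ and integrating by parts, we obtain
\[
\frac1l\iint_\Sigma|Dv|^2dxdt\le C\iint_{{\rm supp}\,\phi}
\left(\tau^{-3}v^2+\tau^{-1}|v||e|+|v_t||e|\right)dxdt.
\]
Let $N_1$ be the supremum of $l^{1-8\eta}\iint_\Sigma|Dv|^2dxdt$ over $x_0$ and $l\ge\tau_0$.
It is finite.
The support of $\phi$ is covered by a bounded number of the sets $\Sigma(\cdot,l')$
for each $l'=2^il$, $i\ge-1$.
On each of them, $\|e\|_{L^2}\le Cl'^{-3/2+4\eta}$,
and so the last integral is at most $C(1+\sqrt{N_1})l'^{-2+8\eta}$.
Summing in $i$, we get $N_1\le C(1+\sqrt{N_1})$. This proves (\ref{st}).

\step{[The 3rd step] Pointwise bound.}
For functions vanishing for $t\le0$,
the energy and Strichartz estimates in $\R^4$ (see \cite{KT98}) read
\[
\|DU\|_{L^\infty_tL^2_x}+\|U\|_{L^\infty_tL^4_x}+\|U\|_{L^2_tL^8_x}\le C\|\Box U\|_{L^1_tL^2_x}.
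\]
By finite propagation, this holds with all norms restricted to
$\Omega_l=\{\tau\ge l,\ |x-x_0|\le2\tau\}$.
By (\ref{semi}), (\ref{st}) and the embedding $H^1\subset L^4$,
the norm of $\Box v$ in $L^1_tL^2_x(\Sigma(x_0,l))$ is at most $Cl^{-1+8\eta}$.
Since the sets $\Sigma(x_0,2^il)$, $i\ge0$, cover $\Omega_l$, we get
\begin{equation}
\label{H1}
[v]_1\le C\tau^{8\eta},\quad\|v\|_{L^2_tL^8_x(\Omega_l)}\le Cl^{-1+8\eta}.
\end{equation}
Let $N_2=\sup_{t\le T'}\tau^{-24\eta}[v]_2$. On the ball $|x-x_0|\le2\tau$,
\[
\|\nabla v\|_{L^{8/3}}\le\|\nabla v\|_{L^2}^{1/2}\|\nabla v\|_{L^4}^{1/2}
\le C\sqrt{N_2}\,\tau^{-3/2+16\eta}.
\]
By H\"older's inequality and (\ref{H1}),
the norm of $\Box\nabla v=2v\nabla v+\nabla e$ in $L^1_tL^2_x(\Omega_l)$
is at most $C(1+\sqrt{N_2})l^{-2+24\eta}$.
The energy estimate gives $N_2\le C(1+\sqrt{N_2})$, that is, $[v]_2\le C\tau^{24\eta}$.
Finally, the embedding $H^{17/8}\subset L^\infty$, interpolation and (\ref{rough}) yield
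\[
\tau^2|v|\le C[v]_2^{7/8}[v]_3^{1/8}\le C\tau^{21\eta+\kappa/2}.
\]
Since $21\eta<\kappa/2$, the first bound in (\ref{boot2}) is also improved if $\tau_0$ is large.
This completes the proof of Proposition \ref{prop:interior}.
\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{thm:criterion}}
In view of Theorem \ref{thm:limit}, it is enough to prove the following proposition.
\begin{prop}
\label{prop:generic}
For every $k>0$, the set ${\cal E}$ of data in ${\cal D}_k$ with $s_*=\infty$
is closed and has no interior point.
\end{prop}
We first study global solutions of (\ref{reduced}). As before, $a=P^{-1}m$.
\begin{lem}
\label{lem:sign}
If $s_*=\infty$, then $m_0\le m(s)\le0$ and $\|m(s)\|_{L^1}\le4\pi^2/s$ for $s>0$.
\end{lem}
\pf
The function $y=\int m\,dS=\int a\,dS$ satisfies
$y'=\frac12\|a\|_{L^2}^2\ge y^2/(4\pi^2)$.
Since it is global, we have $-4\pi^2/s\le y\le0$ and $\int_0^\infty\|a\|_{L^2}^2ds<\infty$.
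As $m$ is nondecreasing in $s$, it converges in $L^1$ to some $m_\infty$.
Then $a$ converges to $P^{-1}m_\infty$ in $L^1$, and this limit must vanish.
Hence $m_\infty=0$, and the lemma follows.
\qed
\par
The next lemma shows that the initial values of two global solutions
cannot differ by a rapidly oscillating function.
\begin{lem}
\label{lem:rigid}
Let $m^\pm$ be global solutions of (\ref{reduced}) whose initial values satisfy
$|m_0^\pm|\le M_0$. For every $0<\vartheta<1$, we have
\[
\|m_0^+-m_0^-\|_{L^1}\le C(\vartheta,M_0)\|m_0^+-m_0^-\|_{H^{-1/2}}^\vartheta.
\]
\end{lem}
\pf
Put $d=\|m_0^+-m_0^-\|_{H^{-1/2}}$, which we may assume positive, and $w=a^+-a^-$. Then
\begin{equation}
\label{diff}
\p_s(m^+-m^-)=\p_sPw=\frac12(a^++a^-)w.
\end{equation}
By Lemma \ref{lem:sign}, $a^\pm\le0$.
Hence $\langle w,Pw\rangle$ is nonincreasing, and $\|w(s)\|_{L^3}\le Cd$ for all $s$.
The same lemma and interpolation give
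\[
\|a^\pm(s)\|_{L^{3/2}}\le C\|m^\pm(s)\|_{L^{1/\vartheta}}\le Cs^{-\vartheta}.
\]
Integrating (\ref{diff}) over $[0,s]$, we obtain
$\|m_0^+-m_0^-\|_{L^1}\le8\pi^2/s+Cds^{1-\vartheta}$.
It remains to take $s=1/d$ and to note that $d\le CM_0$.
\qed
\par\noindent
{\bf Proof of Proposition \ref{prop:generic}.}
The map $(f,g)\mapsto m_0$ is continuous from ${\cal D}_k$ to $X$.
For data in the closure of ${\cal E}$,
Lemma \ref{lem:sign} and continuous dependence give $m_0\le m(s)\le0$ on $[0,s_*)$.
Then $a$ is bounded, and $s_*=\infty$. Thus ${\cal E}$ is closed.
\par
Suppose that ${\cal E}$ contains all the data in ${\cal D}_k$
which are sufficiently close to some $(f,g)$ in some $C^j$ norm.
Take an even function $\phi\in C_0^\infty((-k/8,k/8))$ with $\phi\ge0$ and $\phi\not\equiv0$.
For large $\nu$, define $g_\nu$ by
\[
\wh g_\nu(\xi)=\wh\phi(|\xi|-\nu)+\wh\phi(|\xi|+\nu)
=2\int_\R\phi(y)\cos(\nu y)\cos(y|\xi|)dy.
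\]
This function is real and smooth, with $\|g_\nu\|_{C^j}\le C\nu^{j+3}$.
By finite propagation for $\cos(y|\nabla|)$, it is supported in $\{|x|\le k/8\}$.
Let $x_*=(k/2,0,0,0)$, $J=j+4$, and
\[
g^\pm(x)=g(x)+\nu^{-J}\{g_\nu(x)\pm g_\nu(x-x_*)\}.
\]
Then $(f,g^\pm)\in{\cal E}$ for large $\nu$,
and the corresponding functions $m_0^\pm$ are uniformly bounded.
Since $\wh f$ and $\wh g$ decrease rapidly, (\ref{m0}) gives
\[
m_0^+-m_0^-=\frac{\nu^{-2J}}{8\pi^4}\int_0^\infty
p(\rho,\omega)\wh g_\nu(\rho\omega)^2\cos\frac{\rho k\omega_1}2\,\rho\,d\rho+O(\nu^{-l})
\]
for every $l$.
Let $i$ be the largest index in (\ref{p}) such that $p_i\not\equiv0$ on $\Sp$.
It exists because $p_0=1$. Put $N=2J-2i-1>0$.
Substituting $\rho=\nu+\rho'$, we find, uniformly in $\omega$,
\[
m_0^+-m_0^-=\frac{\nu^{-N}}{4\pi^3}\left\{p_i(\omega)\,
(\phi*\phi)\Bigl(\frac{k\omega_1}2\Bigr)\cos\frac{\nu k\omega_1}2+O(\nu^{-1})\right\}.
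\]
The amplitude of the cosine is smooth and does not vanish identically,
because the polynomial $p_i$ is nonzero on a dense subset of $\Sp$.
Hence the $L^1$ norm of the braces is bounded from below.
The amplitude is supported in $\{|\omega_1|\le1/2\}$, where $\omega_1$ has no critical point.
Integrating by parts, we see that the braces are $O(\nu^{-1})$ in $H^{-1}$,
and therefore $O(\nu^{-1/2})$ in $H^{-1/2}$.
Lemma \ref{lem:rigid} now gives
\[
\nu^{-N}\le C\nu^{-(N+1/2)\vartheta}.
\]
This is false for large $\nu$ if $\vartheta$ is close to $1$.
The proposition, and with it Theorem \ref{thm:criterion}, is proved.
\qed

\end{document}
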